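\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{sct}[thm]{}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\FF{\mathbb F}\def\GG{\mathbb G}\def\SS{\mathbb S}\def\ZZ{\mathbb Z}
\def\WW{\mathbb W}\def\QQ{\mathbb Q}\def\one{\mathbf 1}\def\mm{\mathfrak m}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cM{\mathcal M}\def\cU{\mathcal U}\def\cW{\mathcal W}
\def\Gal{\mathrm{Gal}}\def\Fil{\mathrm{Fil}}\def\gr{\mathrm{gr}}
\def\map{\mathrm{map}}\def\Hom{\mathrm{Hom}}\def\Tor{\mathrm{Tor}}
\def\Ext{\mathrm{Ext}}\def\tr{\mathrm{tr}}\def\colim{\operatorname{colim}}
\newcommand{\cell}[1]{\langle #1\rangle}

\begin{document}

\title[A self-dual resolution of the $K(n)$-local sphere]{A self-dual resolution of the $K(n)$-local sphere at all heights and all primes}
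\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ and every height $n$, we resolve $L_{K(n)}S^0$ in $n^2$ steps by finite wedges of spectra $E_n^{hF}$, where $F$ is a finite subgroup of the Morava stabilizer group. We show that no shorter tower exists. We also construct a resolution of the same length whose tower is equivalent to its own Spanier--Whitehead dual. This extends the theorem of Goerss, Henn, Mahowald and Rezk for $n=2$ and $p=3$, together with the symmetry they observed in it. The construction needs no calculation of the homotopy groups of the $E_n^{hF}$.
\end{abstract}
\maketitle

The chromatic approach to stable homotopy theory assembles the $p$-local sphere from its localizations at the Morava $K$-theories $K(n)$. By Devinatz and Hopkins \cite{DH}, the localization $L_{K(n)}S^0$ is the homotopy fixed point spectrum of the Lubin--Tate theory $E=E_n$ under the Morava stabilizer group $\GG=\SS\rtimes\Gal$. This is a compact $p$-adic analytic group of dimension $d=n^2$. When $p-1$ divides $n$, the group $\SS$ contains $p$-torsion and has infinite cohomological dimension. One cannot then hope for a finite resolution of the sphere by copies of $E$, but one can hope for a finite resolution by the spectra $E^{hF}$ with $F$ finite.

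For $n=2$ and $p=3$, Goerss, Henn, Mahowald and Rezk \cite{GHMR} found such a resolution:
\begin{align*}
L_{K(2)}S^0\to E^{hG_{24}}&\to \Sigma^8E^{hSD_{16}}\vee E^{hG_{24}}\to \Sigma^8E^{hSD_{16}}\vee\Sigma^{40}E^{hSD_{16}}\\
&\to \Sigma^{40}E^{hSD_{16}}\vee\Sigma^{48}E^{hG_{24}}\to\Sigma^{48}E^{hG_{24}} .
\end{align*}
They pointed out its symmetry and suggested that Poincar\'e duality for $\GG$ should account for it. Henn \cite{H1} then constructed resolutions when $p-1\nmid n$, and when $n=p-1$ with $p$ odd. The case $n=p=2$ is treated in \cite{Bea,BG,H2,BBH}, and height one is classical. To our knowledge these are the only cases in the literature; see \cite[\S5]{BB} for a survey.

Two general results should also be mentioned. Symonds \cite{Sy} showed that finite permutation resolutions exist for profinite groups of finite virtual cohomological dimension, so the main difficulty is topological. Hovey and Strickland \cite[Thm.~8.9]{HS} showed that $L_{K(n)}S^0$ lies in the thick subcategory generated by $E$. That gives neither an exact sequence of Morava modules nor the length $n^2$.

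In this paper a \emph{resolution} is a sequence of spectra which is exact in $E_*$-homology and comes from a finite tower of fibrations (Definition \ref{res}). In particular, successive composites are null and all Toda brackets contain zero. Our first result is the following (see Theorems \ref{closed} and \ref{sphere}).

\begin{thm}\label{A}
Let $p$ be any prime, let $n\ge1$, and put $d=n^2$. There is a resolution
$$L_{K(n)}S^0\to Z_0\to Z_1\to\cdots\to Z_d$$
in which each $Z_k$ is a finite wedge of spectra $E^{hP}$, with $P$ a finite $p$-subgroup of $\SS$.

The length is optimal: $L_{K(n)}S^0$ is not a retract of any spectrum built in fewer than $d+1$ layers from finite wedges of $K(n)$-local modules over spectra $E^{hF}$, with $F\subseteq\GG$ finite.
\end{thm}

No suspensions and no retracts are needed in the terms $Z_k$. We also resolve $E^{hH}$ in the optimal number of steps for every closed subgroup $H\subseteq\GG$.

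The second result concerns the symmetry. Write $DZ$ for the function spectrum $\map(Z,L_{K(n)}S^0)$. Behrens \cite{Beh} proved that $DE^{hG_{24}}\simeq\Sigma^{44}E^{hG_{24}}$ for $n=2$ and $p=3$. Hence $\Sigma^4D$ reverses the list of terms displayed above; see also \cite{Bo,BGHS}. We show that at every height there is a resolution for which this happens to the whole tower (see Theorem \ref{selfdual}).

\begin{thm}\label{B}
For all $p$ and $n$ there is a resolution
$$L_{K(n)}S^0\to B_0\to B_1\vee\Sigma^dDB_{d-1}\to\cdots\to B_{d-1}\vee\Sigma^dDB_1\to\Sigma^dDB_0$$
which is equivalent, as a filtered spectrum, to its Spanier--Whitehead dual. Each $B_k$ is a finite wedge of even suspensions of spectra $E^{hF}$ with $F\subseteq\SS$ finite. If $k\ge d/2$, the groups $F$ occurring in $B_k$ have central Sylow $p$-subgroups.
\end{thm}

The last assertion gives the resolution the general shape of the one in \cite{GHMR}; see Remark \ref{shape}. We do not compute the multiplicities of the summands. We also do not claim to recover the very small tower of \cite{GHMR} when $n=2$ and $p=3$.

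In \cite{GHMR} an algebraic resolution is realized by calculating enough of $\pi_*E^{hF}$ to see that the obstructions vanish. Such calculations are not available in general, and we avoid them. In Section 3 we construct an algebraic resolution which remains exact on the fixed points of every finite $p$-subgroup of $\SS$. In Section 4 we realize it by a cell complex in a category where all the relevant mapping spectra are connective. The Hurewicz theorem then removes every obstruction, as in the work of Wall \cite{Wa} and its equivariant form \cite{Lueck}. Only after this do we map the complex into $E$, and Section 5 deduces Theorem \ref{A}. In Section 6 we obtain the self-dual tower as the fiber of a bilinear form, imitating the boundary construction of algebraic surgery \cite{Ra}.

\section{The Morava stabilizer group and its coefficient systems}

This section fixes notation and describes the category in which the algebraic resolution will live.

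\begin{sct}\label{lazard}
Let $\Gamma$ be a compact $p$-adic analytic group. We use the following standard facts \cite{DDMS,Laz,Se,SW}. Closed subgroups and quotients of $\Gamma$ are analytic. The ring $\ZZ_p[[\Gamma]]$ is Noetherian. The finite $p$-subgroups of $\Gamma$ fall into finitely many conjugacy classes. There is an open normal torsion-free pro-$p$ subgroup. Finally, a torsion-free analytic pro-$p$ group of dimension $m$ is a Poincar\'e duality group of dimension $m$.
\end{sct}

\begin{sct}\label{group}
Put $q=p^n$, $\WW=W(\FF_q)$ and $\Gal=\Gal(\FF_q/\FF_p)$. The group $\SS$ is the group of units in the maximal order of a central division algebra of dimension $d$ over $\QQ_p$. Let $S$ be its Sylow pro-$p$ subgroup. Then $S$ is open and normal in $\GG$, and $\GG/S=\FF_q^\times\rtimes\Gal$. The group $\GG$ acts on $\WW$ through $\Gal$. Throughout the paper, $P$ and $Q$ denote finite subgroups of $S$, and $e$ denotes the trivial subgroup.

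Let $\GG^1$ be the kernel of the reduced determinant \cite[1.3]{GHMR}. Then $\GG/\GG^1\cong\ZZ_p$, so $\GG^1$ contains every finite subgroup. The center of $\GG$ has open image in this quotient. A noncentral element of $\SS$ generates a proper field extension of $\QQ_p$, so its centralizer has dimension at most $d/2$. Therefore
\begin{equation}\label{cent}
\dim C_{\GG^1}(P)\le d/2-1\qquad\text{if $P$ is not central.}
\end{equation}
\end{sct}

\begin{sct}\label{coeff}
Let $(G,O)$ be either $(\GG,\WW)$ or $(S,\ZZ_p)$. Let $O_\phi[[G]]$ be the completed group ring, twisted by the action of $G$ on $O$. For a profinite $G$-set $Y$, always assumed second countable, put
$$M_Y(P)=O[[Y^P]]\subseteq O[[Y]].$$
An element $x\in M_Y(Q)$ determines the $O_\phi[[G]]$-linear map $O[[G/Q]]\to O[[Y]]$ which sends the identity coset to $x$. This map carries $M_{G/Q}(P)$ into $M_Y(P)$ for all $P$.

We thus obtain a linear category $\cB$ whose objects are the finite subgroups of $S$, with $\cB(P,Q)=M_{G/Q}(P)$. A \emph{coefficient system} is an additive contravariant functor from $\cB$ to abelian groups. Each $M_Y$ is one. We call a finite sum of systems $M_{G/P}$ \emph{free}, and a summand of a free system \emph{projective}.

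There are finitely many isomorphism classes of objects in $\cB$. Their endomorphism rings are, up to passing to opposites, the rings $O_\phi[[N_G(P)/P]]$, which are Noetherian and semiperfect. Coefficient systems are therefore modules over a single semiperfect ring.

If $H\subseteq G$ is closed, the $N_G(P)$-orbits in $(G/H)^P$ correspond to the $H$-conjugacy classes of those subgroups of $H$ which are $G$-conjugate to $P$. There are finitely many of these, so the values of $M_{G/H}$ are finitely generated. It follows that every subsystem of $M_{G/H}$, or of a free system, is finitely generated.

Consequently $M_{G/H}$ has a minimal resolution by finitely generated projectives. As over any semiperfect ring, it is a summand of every projective resolution, and any lift of an automorphism of $M_{G/H}$ to it is an automorphism. For $G=S$ the endomorphism rings are local, so all projectives are free.
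\end{sct}

For $G=\GG$ the projectives can be described as follows. Choose a complement $L$ to the normal Sylow subgroup $N_S(P)$ of $N_\SS(P)$; it embeds in $\FF_q^\times$. Each character $\chi:L\to\WW^\times$ gives an idempotent $e_\chi\in\WW[L]$, and hence a summand $e_\chi M_{\GG/P}$ of $M_{\GG/P}$.

\begin{lem}\label{isotypic}
If $C$ is a summand of $M_{\GG/P}$, then $C^{\oplus n}$ is a finite sum of systems $e_\chi M_{\GG/P}$.
\end{lem}

\begin{proof}
Let $\bar N$ be the image of $N_\GG(P)$ in $\FF_q^\times\rtimes\Gal$, so that $L=\bar N\cap\FF_q^\times$. The kernel of the map from $\WW_\phi[[N_\GG(P)/P]]$ onto the twisted group ring of $\bar N$ over $\FF_q$ lies in the radical.

An element of $\bar N$ acts on $L$ and on $\FF_q$ by the same power of Frobenius. Hence each $e_\chi$ is central in this quotient ring. Its block is a crossed product of $\FF_q$ with $\bar N/L\subseteq\Gal$, and so is an $r\times r$ matrix algebra over a finite field, where $r=|\bar N/L|$.

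Thus $e_\chi M_{\GG/P}$ is a sum of $r$ copies of one indecomposable system. Since $\sum e_\chi=1$ and $r$ divides $n$, the Krull--Schmidt theorem gives the result.
\end{proof}

\section{The $K(n)$-local category and the spectra $E^{hF}$}

We now collect what we need about $K(n)$-local spectra. Smash products and colimits of such spectra are understood to be localized. We write $\one=L_{K(n)}S^0$ and $E_*Z=\pi_*(E\wedge Z)$. We fix a finite spectrum $\cM$ of type $n$. The notation $C(Y,-)$ means continuous functions on $Y$.

Devinatz and Hopkins \cite{DH} construct a contravariant functor $\GG/V\mapsto E^{hV}$ from orbits with open isotropy to $K(n)$-local $E_\infty$-rings, with $E^{h\GG}\simeq\one$. For a closed subgroup $H$ they define $E^{hH}=\colim E^{hV}$, the colimit over open $V\supseteq H$. This is the usual homotopy fixed point spectrum when $H$ is finite, and in general
\begin{equation}\label{morava}
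E_*E^{hH}\cong C(\GG/H,E_*).
\end{equation}

Let $K=E/\mm$ be two-periodic Morava $K$-theory. We say that $Z$ has \emph{parity $k$} if $K_*Z$ is concentrated in degrees congruent to $k$ modulo $2$. In that case $E\wedge Z$ is a wedge of copies of $\Sigma^kE$ as an $E$-module \cite[Prop.~8.4]{HS}.

A \emph{filtered spectrum} $Z$ will mean a diagram $\cdots\to\Fil^{k+1}Z\to\Fil^kZ\to\cdots$ of $K(n)$-local spectra which is zero for $k\gg0$ and constant for $k\ll0$. The constant value is the underlying spectrum, also written $Z$. We put $\gr^kZ=\Fil^kZ/\Fil^{k+1}Z$.

\begin{defn}\label{res}
A \emph{resolution} of length $\ell$ of a spectrum $Z$ is a filtration with $\Fil^0Z=Z$ and $\Fil^{\ell+1}Z=0$, such that $\Fil^kZ$ has parity $k$ for all $k\ge0$. Its \emph{terms} are the spectra $Z_k=\Sigma^k\gr^kZ$.
\end{defn}

The cofiber sequences $\Sigma^k\Fil^kZ\to Z_k\to\Sigma^{k+1}\Fil^{k+1}Z$ then consist of spectra of parity $0$. They splice to an exact sequence of Morava modules
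$$0\to E_*Z\to E_*Z_0\to\cdots\to E_*Z_\ell\to0 .$$
The spectra $Z/\Fil^{k+1}Z$ form a tower with fibers $\Sigma^{-k}Z_k$ and with $Z$ at the top.

\begin{sct}\label{fil}
Filtered spectra have a symmetric product $\otimes$, given by Day convolution, and internal function objects. Define $Z(j)$ by $\Fil^kZ(j)=\Fil^{k-j}Z$. Thus $\one(j)$ is the sphere placed in filtration $j$. The structure maps give a map $Z(j-1)\to Z(j)$ which is null on associated graded spectra. A filtered map $Z\to\one(j)$ is the same as a map of spectra $Z/\Fil^{j+1}Z\to\one$.

We define the \emph{dual} of $Z$ to be $Z^\vee=\Hom(Z,\one(d))$. Explicitly,
\begin{equation}\label{dualfil}
\Fil^kZ^\vee=D(Z/\Fil^{d+1-k}Z),\qquad \gr^kZ^\vee=D\,\gr^{d-k}Z .
\end{equation}
So the $k$th term of $Z^\vee$ is $\Sigma^dDZ_{d-k}$. We call $Z$ \emph{self-dual} if $Z\simeq Z^\vee$ as filtered spectra.
\end{sct}

\begin{sct}\label{inputs}
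We quote two further results.

(a) There is an equivalence $DE\simeq\Sigma^{-d}E$ which respects the actions of $\GG$ up to homotopy \cite[Prop.~16]{St}.

(b) If $F\subseteq\GG$ is finite, then $E^{hF}\to E$ is a faithful Galois extension \cite[\S6]{MM}, and so it admits descent \cite[\S\S3--4]{Ma}. Thus $E$, as a spectrum with $F$-action, lies in the thick subcategory generated by $F_+\wedge E$. Moreover, the homotopy fixed point spectral sequence for $E^{hF}$ degenerates at a finite page with a horizontal vanishing line.
\end{sct}

\begin{lem}\label{reflexive}
{\rm 1)} Let $Z$ lie in the thick subcategory generated by $E$; for example, $Z=E^{hP}$. Then each $\pi_t(Z\wedge\cM)$ is finite, and $Z\to D^2Z$ is an equivalence.

{\rm 2)} The dual of $E^{hP}\to E$ induces an equivalence $(DE)_{hP}\to DE^{hP}$.
\end{lem}

\begin{proof}
By \ref{inputs}(b), $E^{hP}$ lies in the thick subcategory generated by $E$. It is enough to prove 1) for $Z=E$, where the finiteness is clear. The natural map $DE\to D^3E$ is split injective. By \ref{inputs}(a), its source and target are both equivalent to $\Sigma^{-d}E$. After smashing with $\cM$, their homotopy groups are finite of the same order, so the complementary summand is zero. Thus $DE$ is reflexive, and hence so is $E$.

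For any spectrum $Z$ with $P$-action there is a natural map $(DZ)_{hP}\to D(Z^{hP})$. It is an equivalence for $Z=P_+\wedge E$, and hence for $Z=E$ by \ref{inputs}(b).
\end{proof}

\begin{lem}\label{susp}
With $P$, $L$ and $\chi$ as in Lemma \ref{isotypic}, the summand $e_\chi E^{hP}$ is an even suspension of $E^{hPL}$.
\end{lem}

\begin{proof}
Let $u\in E_{-2}$ be a unit. Then $L$ acts on $u$ modulo $\mm$ by a faithful character $\omega$. The element $\prod_{g\in P}gu$ is a $P$-invariant unit. The groups $H^s(P,E_*)$ are killed by $|P|$ for $s>0$. So the Leibniz rule and \ref{inputs}(b) show that a $p$-power of this element lifts to a class $x\in\pi_*E^{hP}$.

The group $L$ acts on the image of $x$ in $E_*/\mm$ by a character $\omega^{p^a}$, which generates the character group of $L$. Replace $x$ by its projection to the corresponding eigenspace. This does not change its image in $E_*/\mm$. So $x$ is a unit in $E_*$, and multiplication by $x$ is an equivalence on $E^{hP}$.

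Every eigenspace of $\pi_*E^{hP}$ is therefore obtained from $(\pi_*E^{hP})^L=\pi_*E^{hPL}$ by multiplying by a power of $x$. That power gives the required equivalence.
\end{proof}

\section{The algebraic resolution}

The whole of this section is devoted to the following theorem. The existence of some finite resolution is in the spirit of \cite{Sy}, and we claim no novelty for it. We need exactness on fixed points together with the sharp bound on the length, so we give a complete proof.

\begin{thm}\label{alg}
Let $H\subseteq\GG$ be a closed subgroup, and let $C_\bullet$ be the minimal resolution of $M_{\GG/H}$. Then $C_k$ is a summand of a finite sum of systems $M_{\GG/P}$ with $P\subseteq H\cap S$ and $\dim C_H(P)\ge k$. In particular, $C_k=0$ for $k>\dim H$.
\end{thm}

We first work over the pro-$p$ group $S$. Let $Y$ be an orbit of $S$ with closed isotropy groups $S_y$. The minimal resolution of $M_Y$ has the form $M_{Y_\bullet}$, where each $Y_k$ is a finite union of orbits $S/P$. Reducing modulo $p$ gives, for every $P$, an exact sequence
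\begin{equation}\label{fixedres}
\cdots\to\FF_p[[Y_1^P]]\to\FF_p[[Y_0^P]]\to\FF_p[[Y^P]]\to0 .
\end{equation}
Each of these is a subcomplex of the one for $P=e$. Minimality means that any component of the differential between two orbits of type $S/P$ lies in the maximal ideal of $\ZZ_p[[N_S(P)/P]]$. Put
$$\delta(P)=\max_{y\in Y^P}\dim C_{S_y}(P),$$
with $\delta(P)=-1$ if $Y^P$ is empty. Note that $\delta(Q)\le\delta(P)$ when $P\subseteq Q$.

\begin{prop}\label{prop}
If $k>\delta(P)$, then $Y_k^P$ is empty.
\end{prop}

We show first that the resolution is finite. The next lemma is a form of Serre's argument on virtual cohomological dimension \cite[VIII.3]{Br}.

\begin{lem}\label{serre}
Let $\Gamma$ be an analytic pro-$p$ group. Let $I$ be a discrete $\FF_p[[\Gamma]]$-module which is injective over every finite subgroup. Then $H^i(\Gamma,I)=0$ for $i\gg0$.
\end{lem}

\begin{proof}
Let $\Xi$ be a profinite $\Gamma$-set with finite isotropy groups. We claim that $H^i(\Gamma,C(\Xi,I))=0$ for $i>0$. By Shapiro's lemma, a class in this group vanishes on each orbit. Cohomology commutes with filtered colimits, so the class vanishes on an invariant clopen neighborhood of each orbit. Finitely many of these neighborhoods cover $\Xi$, and we may make them disjoint. This proves the claim.

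Choose an open normal torsion-free subgroup $U$ of index $r$. Choose a finite resolution of $\FF_p$ by finitely generated free $\FF_p[[U]]$-modules, and let $T_\bullet$ be its completed $r$th tensor power. The monomial embedding $\Gamma\to U\wr\Sigma_r$ makes $T_\bullet$ a finite resolution of $\FF_p$ by $\Gamma$-modules.

Each $T_j$ has a profinite basis which $U$ permutes freely and $\Gamma$ permutes up to sign. Hence $T_j$ is a summand of some $\FF_p[[\Xi]]$ with $\Xi$ as above. Indeed, take $\Xi$ to be the basis if $p=2$, and the basis together with its negatives if $p$ is odd. The complex of continuous homomorphisms from $T_\bullet$ to $I$ is then a finite resolution of $I$ by modules with no higher cohomology.
\end{proof}

\begin{lem}\label{bounded}
The set $Y_k$ is empty for $k\gg0$.
\end{lem}

\begin{proof}
We show by descending induction on $|P|$ that orbits of type $S/P$ occur in only finitely many degrees. This suffices, as there are finitely many conjugacy classes.

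Choose $\ell\ge0$ so that no isotropy group of order greater than $|P|$ occurs in $Y_k$ for $k>\ell$. Put $\Gamma=N_S(P)/P$. For $k>\ell$, the set $Y_k^P$ has one free $\Gamma$-orbit for each orbit of type $S/P$ in $Y_k$, and no other points. So the part of \eqref{fixedres} in degrees greater than $\ell$ is a minimal free $\FF_p[[\Gamma]]$-resolution of
$$\Omega=\operatorname{coker}\big(\FF_p[[Y^P_{\ell+2}]]\to\FF_p[[Y^P_{\ell+1}]]\big).$$
Let $\Omega^*$ be the Pontryagin dual. We must show that $\Ext^i(\Omega,\FF_p)=H^i(\Gamma,\Omega^*)$ vanishes for $i\gg0$. By Lemma \ref{serre}, it is enough to show that $\Omega^*$ is injective over each finite subgroup $R/P\subseteq\Gamma$.

For this we adapt Brown's argument with the singular set \cite[Ch.~X]{Br}. Write $Y_{-1}=Y$. Let $\cU$ be a set of subgroups between $P$ and $R$ which is closed under passing to larger such subgroups. Put $Y_k(\cU)=\bigcup_{Q\in\cU}Y_k^Q$. This construction preserves unions and intersections of the sets $\cU$, and $\FF_p[[Y_\bullet(\cU)]]$ is a subcomplex of \eqref{fixedres}.

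This subcomplex is exact. If $\cU$ is empty this is trivial, and if $\cU$ has a least element $Q$ it is \eqref{fixedres} for $Q$. Otherwise $\cU$ is a union of two smaller sets of the same kind, and we use induction and the Mayer--Vietoris sequence.

Now let $\cU$ consist of all $Q$ with $P\subsetneq Q\subseteq R$. The quotient complex $\FF_p[[Y_\bullet^P]]/\FF_p[[Y_\bullet(\cU)]]$ is exact. It agrees with \eqref{fixedres} in degrees greater than $\ell$. The Pontryagin dual of its $k$th term is the space of compactly supported functions on $Y_k^P\setminus Y_k(\cU)$, where $R/P$ acts freely. This is a union of free $\FF_p[R/P]$-modules, and hence is injective.

The dual complex is therefore an exact complex of injectives beginning in degree $-1$, so it splits. Its module of cocycles in degree $\ell+1$ is $\Omega^*$, which is thus injective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
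We use the norm element, as in Smith theory. Let $\ell$ be the largest degree with $Y_\ell^P$ nonempty, and suppose that $\ell>\delta(P)$. Choose $Q\supseteq P$ of maximal order with $Y_\ell^Q$ nonempty. Then $\Gamma=N_S(Q)/Q$ acts freely on $Y_\ell^Q$, and $Y_k^Q$ is empty for $k>\ell$.

Let $U\subseteq\Gamma$ be open, normal and torsion-free. It acts freely on each $Y_k^Q$, $k\ge0$, with finitely many orbits. So the complex $\FF_p[Y^Q_\bullet/U]$, in nonnegative degrees, computes
$$H_*(U,\FF_p[[Y^Q]])=\bigoplus_{y\in Y^Q/U}H_*(U_y,\FF_p).$$
Each $U_y$ is torsion-free of dimension at most $\delta(Q)<\ell$. Hence this homology vanishes in degree $\ell$, and the differential $\partial$ is injective on $\FF_p[Y_\ell^Q/U]$.

Let $\nu$ be the sum of the elements of the finite $p$-group $\Gamma/U$, and let $x\in Y^Q_\ell/U$. The action is free, so $\nu x\ne0$. We claim that $\nu\,\partial x=0$.

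By minimality, the components of $\partial x$ coming from orbits of type $S/Q$ lie in the augmentation ideal, which $\nu$ kills. Any other point of $Y_{\ell-1}^Q$ has isotropy group $Q'\supsetneq Q$. It is fixed by the nontrivial $p$-group $N_{Q'}(Q)/Q$, which injects into $\Gamma/U$. So $\nu$ kills its class as well. Thus $\partial(\nu x)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
Put $H_1=H\cap S$ and take $Y=S/H_1$ above. For every $S$-set $\Xi$ we have
$$(\GG\times_S\Xi)^P=\coprod_{g\in\GG/S}g\,\Xi^{g^{-1}Pg}.$$
So applying $\WW_\phi[[\GG]]\otimes_{\ZZ_p[[S]]}-$ to $M_{Y_\bullet}$ gives a free resolution of $M_{\GG/H_1}$. By Proposition \ref{prop}, its $k$th term involves only conjugates of groups $P\subseteq H_1$ with $\dim C_H(P)\ge k$. It remains to show that $M_{\GG/H}$ is a summand of $M_{\GG/H_1}$.

The kernel of $H/H_1\to\Gal$ has order prime to $p$, and the trace of an unramified extension is surjective. So there is an $a\in\WW$ with $\sum_{h\in H/H_1}h(a)=1$. The formula
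$$gH\mapsto\sum_{h\in H/H_1}gh(a)\cdot ghH_1$$
defines a $\WW_\phi[[\GG]]$-linear section of $\WW[[\GG/H_1]]\to\WW[[\GG/H]]$. If $P$ fixes $gH$, then $g^{-1}Pg$ lies in the normal subgroup $H_1$ of $H$, so $P$ fixes every $ghH_1$. Hence the section is a map of coefficient systems.
\end{proof}

\section{Cell complexes}

In this section we construct a stable $\infty$-category $\cC$ with an exact contravariant functor $\Phi$ to $K(n)$-local spectra. Every finite projective resolution of a system $M_Y$ will be realized in $\cC$.

\begin{sct}
Consider presheaves of spectra on the category of orbits $\GG/V$ with $V$ open, under the objectwise smash product. Let $\cE$ be the presheaf $\GG/V\mapsto E^{hV}$. Let $\cW(\GG/V)$ be the finite \'etale algebra over the $p$-complete sphere with $\pi_0=\WW^V$.

There is a canonical map $\cW\to\cE$ of presheaves of $E_\infty$-rings. To see this, write $E^{hV'}$ as the totalization of $E^{hV'}\wedge E^{\wedge(\bullet+1)}$. \'Etale rigidity \cite[\S7.5]{HA} and \eqref{morava} show that the space of maps $\cW(\GG/V)\to E^{hV'}$ of algebras over the $p$-complete sphere is the discrete set of ring maps $\WW^V\to E_0^{V'}$. The inclusion $\WW\subseteq E_0$ therefore gives a coherent family of maps.

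For a finite $\GG$-set $Y$, let $\cell Y$ be the $\cW$-module $\GG/V\mapsto\cW(\GG/V)\wedge Y^V_+$. Let $\cD$ be the thick subcategory of $\cW$-modules generated by these objects. It is closed under the product $\otimes$ of $\cW$-modules, because $\cell Y\otimes\cell{Y'}=\cell{Y\times Y'}$. Define
$$\Phi(N)=\map_\cW(N,\cE),\qquad N\in\cD .$$
Then $\Phi\cell{\GG/V}=E^{hV}$. The functor $\Phi$ is exact and lax symmetric monoidal. By \eqref{morava} it is strong monoidal on the generators, and hence on $\cD$.

Put $\cC=\mathrm{Pro}(\cD)$. The product extends to $\cC$ and preserves cofiltered limits in each variable. The functor $\Phi$ extends to an exact symmetric monoidal functor which sends cofiltered limits to colimits \cite[\S4.8.1]{HA}. A profinite $\GG$-set $Y=\lim Y_i$ defines an object $\cell Y=\lim\cell{Y_i}$, and $\Phi\cell{\GG/H}=E^{hH}$ for every closed $H$.
\end{sct}

For $N\in\cC$ define the \emph{fixed points} $N^P=\map_\cC(\cell{\GG/P},N)$. This is an ordinary spectrum, not a $K(n)$-local one.

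\begin{lem}\label{moore}
The spectrum $\cell Y^P$ is a Moore spectrum with $\pi_0=M_Y(P)$. Under this identification, composition of maps is the operation described in \ref{coeff}.
\end{lem}

\begin{proof}
For $N\in\cD$ we have $N^P=\colim N(\GG/V)$, the colimit over open $V\supseteq P$. Since $P$ acts trivially on $\WW$, it follows that
$$\pi_*\cell{Y_i}^P=\pi_*S^0\otimes\WW[Y_i^P].$$
These groups are compact in each degree, so there is no $\lim^1$. Since each $\pi_jS^0$ is finitely generated, we get $\pi_*\cell Y^P=\pi_*S^0\otimes\WW[[Y^P]]$. The group $\WW[[Y^P]]$ is torsion-free, which proves the first claim.

The second claim may be checked when $Y$ is finite. Then $\pi_0\cell Y^Q$ is spanned by composites of the $\GG$-maps $\GG/Q\to Y$ with multiplications by elements of $\WW$. For these two kinds of maps the claim follows from naturality.
\end{proof}

A \emph{cell} is a retract of a finite sum of objects $\cell{\GG/P}$. By Lemma \ref{moore}, the homotopy category of cells is the category of finitely generated projective coefficient systems. For every $N$, the homotopy groups and the integral homology groups of the spectra $N^P$ form coefficient systems $\pi_kN$ and $H_kN$. If the cell $c$ corresponds to $C$, then $[\Sigma^kc,N]=\Hom(C,\pi_kN)$.

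A \emph{complex of dimension $\le\ell$} is a sequence $0=X^{(-1)}\to X^{(0)}\to\cdots\to X^{(\ell)}=X$ in which $X^{(k)}/X^{(k-1)}=\Sigma^kc_k$ for cells $c_k$. A \emph{weak equivalence} is a map which is an equivalence on all fixed points.

\begin{prop}\label{realize}
Let $C_\bullet\to M_Y$ be a resolution of length $\ell$ by finitely generated projectives. There is a complex $X$ of dimension $\le\ell$ with cellular chain complex $C_\bullet$, together with a weak equivalence $w:X\to\cell Y$.
\end{prop}

\begin{proof}
Put $\Omega_{-1}=M_Y$, and let $\Omega_k$ be the kernel of $C_k\to\Omega_{k-1}$. Put $N_{-1}=\cell Y$. Suppose that $N_{k-1}$ has been constructed, with fixed points bounded below, and with homology equal to $\Omega_{k-1}$ concentrated in degree $k$. For $k=0$ this holds by Lemma \ref{moore}.

The Hurewicz theorem gives $\pi_kN_{k-1}=\Omega_{k-1}$. So the surjection $C_k\to\Omega_{k-1}$ is induced by a map $\Sigma^kc_k\to N_{k-1}$. Let $N_k$ be its cofiber. The fixed points of $c_k$ are Moore spectra, so the homology of $N_k$ is $\Omega_k$, concentrated in degree $k+1$.

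Since $\Omega_\ell=0$, all fixed points of $N_\ell$ vanish. Take $X^{(k)}$ to be the fiber of $\cell Y\to N_k$.
\end{proof}

\begin{lem}\label{approx}
Let $X$ be a complex of dimension $\le\ell$.

{\rm 1)} If every $N^P$ is $\ell$-connected, then $[X,N]=0$. In particular, $[X,-]$ inverts weak equivalences.

{\rm 2)} Every map $X\to X$ is homotopic to a filtered map.

{\rm 3)} If $w:X\to\cell Y$ is a weak equivalence, so is $w\otimes w:X\otimes X\to\cell{Y\times Y}$.
\end{lem}

\begin{proof}
Part 1) follows by induction on the cells. For 2), lift the map one skeleton at a time. The obstruction at the $k$th step lies in $[\Sigma^kc_k,X/X^{(k)}]=0$.

For 3), let $Y'=\lim Y'_i$ be a profinite $\GG$-set. The formula for fixed points in the proof of Lemma \ref{moore} gives
$$(N\otimes\cell{Y'})^P=\lim_i\,N^P\wedge (Y'_i)^P_+ .$$
So the product with $\cell{Y'}$ preserves weak equivalences. Hence so does the product with any complex.
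\end{proof}

We now pass to spectra. Part 2) of the next result is where Poincar\'e duality enters.

\begin{prop}\label{parity}
Let $X$ be as in Proposition \ref{realize}.

{\rm 1)} The map $\Phi(w)$ is an equivalence. The spectra $\Fil^k=\Phi(X/X^{(k-1)})$ form a resolution of $\Phi\cell Y$ with terms $\Phi(c_k)$.

{\rm 2)} If $Y=\GG/H$ and $0\le k\le\dim H$, then $D\Phi(X^{(k)})$ has parity $d+k$.
\end{prop}

\begin{proof}
1) An element of $\pi_0N^e$ is a map $\cell\GG\to N$, so it gives a map $\Phi(N)\to E$. We obtain a natural homomorphism
$$K_*\otimes_\WW\pi_0N^e\to K^{-*}\Phi(N).$$
By \eqref{morava}, this is an isomorphism for $N=\cell{Y'}$ with $Y'$ finite. Passing to the limit, it is an isomorphism for $Y'$ profinite, and hence for all cells.

The object $N_{k-1}$ is obtained from $\cell Y$ by attaching cells. The resulting spectral sequence for $K^*\Phi(N_{k-1})$ begins with
$$K_*\otimes_\WW\big(C_{k-1}(e)\to\cdots\to C_0(e)\to\WW[[Y]]\big),$$
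where $\WW[[Y]]$ has degree $0$. The complex in parentheses consists of torsion-free modules and is exact except in degree $k$. So $\Phi(N_{k-1})$ has parity $k$, and $\Phi(N_\ell)=0$. The latter shows that $\Phi(w)$ is an equivalence and that $\Fil^k\simeq\Phi(N_{k-1})$.

2) Put $\Lambda=\WW_\phi[[\GG]]$ and $J=K_*DE$. The functor $D\Phi$ is covariant, so the endomorphisms of $\cell\GG$ make $J$ a right $\Lambda$-module. By \ref{inputs}(a) and \eqref{morava}, $J$ is concentrated in degrees congruent to $d$ modulo $2$. In each such degree it is the $\GG$-module $C(\GG,\FF_q)$.

The action of $\ZZ_p[[\GG]]\subseteq\Lambda$ is the continuous extension of this $\GG$-action. Indeed, let $x\in J$ be fixed by an open normal subgroup $U$. The kernel of $\ZZ_p[[\GG]]\to\ZZ_p[\GG/U]$ is generated as a right ideal by finitely many elements $g-1$ with $g\in U$, so it kills $x$.

For any closed subgroup $H'$ we have $\WW[[\GG/H']]=\Lambda\otimes_{\ZZ_p[[H']]}\ZZ_p$, and $\Lambda$ is flat over $\ZZ_p[[H']]$. So
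$$\Tor_j^\Lambda(J,\WW[[\GG/H']])=H_j(H',J).$$
As an $H'$-module, $J$ is a sum of copies of $C(H',\FF_p)$. Let $V\subseteq H'$ be an open torsion-free pro-$p$ subgroup. Shapiro's lemma and Poincar\'e duality give
$$H_j(H',C(H',\FF_p))\cong H_j(V,C(V,\FF_p))\cong H^{\dim H'-j}(V,C(V,\FF_p)).$$
Thus the Tor groups vanish for $j\ne\dim H'$. Taking $H'$ finite shows that $J\otimes_\Lambda C_\bullet(e)$ computes $\Tor^\Lambda_*(J,\WW[[\GG/H]])$. Taking $H'=H$ then shows that this complex is exact in degrees less than $\dim H$.

There is a natural map $J\otimes_\Lambda\pi_0N^e\to K_*D\Phi(N)$. For $N=\cell{\GG/P}$ it is the map $H_0(P,J)\to K_*DE^{hP}$. This is an isomorphism by Lemma \ref{reflexive}.2, since $J$ has no higher $P$-homology.

So the spectral sequence for $K_*D\Phi(X^{(k)})$ begins with the part of $J\otimes_\Lambda C_\bullet(e)$ in degrees at most $k$. This has homology only in degree $k$, and the result follows.
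\end{proof}

\section{The tower}

We can now build the resolutions and prove that they cannot be shortened. The lower bound uses the ghost lemma \cite{Ch}.

\begin{thm}\label{closed}
Let $H\subseteq\GG$ be a closed subgroup of dimension $m$.

{\rm 1)} The spectrum $E^{hH}$ has a resolution of length $m$. Its $k$th term is a retract of a finite wedge of spectra $E^{hP}$ with $P\subseteq H\cap S$ and $\dim C_H(P)\ge k$.

{\rm 2)} Suppose that $E^{hH}$ is a retract of a filtered spectrum with $\ell+1$ layers. Suppose that each layer is a retract of a finite wedge of $K(n)$-local modules over spectra $E^{hF}$, with $F\subseteq\GG$ finite. Then $\ell\ge m$.
\end{thm}

\begin{proof}
Part 1) follows from Theorem \ref{alg} and Propositions \ref{realize} and \ref{parity}.1. Let $X$ be the complex which appears there.

For 2), choose an open normal torsion-free subgroup $U\subseteq\GG$, and put $T=E^{hU}$. By \eqref{morava}, $T$ has parity $0$. Its $E_*$-homology is finitely generated, so it is dualizable \cite[Thm.~8.6]{HS}. For finite $F$, the set $\GG/U\times\GG/F$ is a finite union of free orbits. Hence there is a ring map $E\to T\wedge E^{hF}$.

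The dual of an $E^{hF}$-module is again an $E^{hF}$-module. It follows that $T\wedge DE^{hH}$ is a retract of a spectrum with $\ell+1$ layers, each a retract of a $K(n)$-local $E$-module.

Call a map a \emph{ghost} if its composite with every map to a $K(n)$-local $E$-module is null. Lifting through one layer at a time shows that any composite of $\ell+1$ ghosts ending in $T\wedge DE^{hH}$ is null.

Now consider the $m$ maps
$$T\wedge D\Phi(X^{(0)})\to T\wedge D\Phi(X^{(1)})\to\cdots\to T\wedge D\Phi(X^{(m)})=T\wedge DE^{hH}.$$
By Proposition \ref{parity}.2, the source and target of each map have opposite parities. So each map becomes a null map of $E$-modules after smashing with $E$, and is therefore a ghost.

The composite is the dual of $DT\wedge E^{hH}\to DT\wedge\Phi(c_0)$. This map is injective on $K_*$-homology and its source is nonzero, so it is not null. Both spectra are reflexive, by 1), Lemma \ref{reflexive} and the dualizability of $T$. Hence the composite is not null either, and $m<\ell+1$.
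\end{proof}

For the rest of the paper put $Y=\GG/\GG^1\cong\ZZ_p$. Let $\psi:Y\to Y$ be translation by a topological generator. Every finite subgroup acts trivially on $Y$, so there is an exact sequence of coefficient systems
\begin{equation}\label{circle}
0\to M_Y\xrightarrow{\ \psi-1\ }M_Y\to M_{\GG/\GG}\to0 .
\end{equation}
Let $C_\bullet$ be the minimal resolution of $M_Y$. It has length at most $d-1$.

\begin{thm}\label{sphere}
The spectrum $L_{K(n)}S^0$ has a resolution of length $d$ whose terms are finite wedges of spectra $E^{hP}$.
\end{thm}

\begin{proof}
Lift $\psi-1$ to a chain endomorphism of $C_\bullet$. By \eqref{circle}, its mapping cone is a projective resolution of $M_{\GG/\GG}$, with $k$th term $C_k\oplus C_{k-1}$.

For $0\le k\le d-1$, choose a projective $C'_k$ such that $C_k\oplus C'_k$ is free. Add to the cone the complex given by the identity of $C'_k$, placed in degrees $k+1$ and $k$. The result is a free resolution of length $d$. Apply Propositions \ref{realize} and \ref{parity}.1 to it.
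\end{proof}

Together with Theorem \ref{closed}.2 for $H=\GG$, this proves Theorem \ref{A}.

\section{The self-dual tower}

In this last section we double the resolution of $E^{h\GG^1}$ to obtain a self-dual resolution of the sphere. Let $w:X\to\cell Y$ realize $C_\bullet$, so that $X$ has dimension $\le d-1$. Let $A$ be the resulting filtered spectrum. Its underlying spectrum is $E^{h\GG^1}$, and its terms are $A_k=\Phi(c_k)$. Note that $A_d=0$.

\begin{thm}\label{selfdual}
{\rm 1)} The spectrum $L_{K(n)}S^0$ has a self-dual resolution of length $d$ with terms $A_k\vee\Sigma^dDA_{d-k}$.

{\rm 2)} Let $B_k$ be the wedge of $n$ copies of $A_k$. There is also a self-dual resolution with terms $B_k\vee\Sigma^dDB_{d-k}$, and the $B_k$ have the properties stated in Theorem \ref{B}.
\end{thm}

We write $\psi$ also for the induced self-map of $A$. The $K$-cohomology calculation in Proposition \ref{parity}, together with \eqref{circle}, gives a cofiber sequence of underlying spectra
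\begin{equation}\label{trace}
\one\to A\xrightarrow{\ \psi-1\ }A\xrightarrow{\ \tr\ }\Sigma\one .
\end{equation}
In particular, $\tr\circ\psi\simeq\tr$. Let $\theta:A\to\Sigma DA$ be adjoint to the multiplication $A\wedge A\to A$ followed by $\tr$.

\begin{lem}\label{perfect}
The map $\theta$ is an equivalence of underlying spectra.
\end{lem}

\begin{proof}
It is enough to check this after smashing with $\cM$. Fix $t$ and put $\Pi=\pi_t(A\wedge\cM)$. This is a finite group by Theorem \ref{closed}.1 and Lemma \ref{reflexive}.

Let $V_i\subseteq\GG$ be the preimage of $p^iY$, so that $A=\colim E^{hV_i}$. This shows that $Y$ acts continuously on $\Pi$. Since $A\wedge E^{hV_i}$ is a product of copies of $A$ indexed by $Y/p^iY$, we have
$$\pi_t\map(A,A\wedge\cM)=\lim_i\Pi[Y/p^iY]=\Pi[[Y]].$$
Here $z[y]$ denotes the map $x\mapsto z\cdot y(x)$, for $z\in\Pi$ and $y\in Y$. Composition with $\psi$ acts diagonally on $\Pi[[Y]]$. The adjoint of the multiplication is the map $z\mapsto z[1]$.

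The automorphism $z[y]\mapsto y^{-1}(z)[y]$ fixes the elements $z[1]$ and turns the diagonal action into translation. So it identifies $\psi-1$ with multiplication by $s$ on the module of power series $\Pi[[s]]$. This map is injective, and the constants map isomorphically onto its cokernel. Now apply $\map(A,-\wedge\cM)$ to \eqref{trace}.
\end{proof}

Next we make these pairings compatible with the filtration. Give $X\otimes X$ the product filtration by skeleta. Its $j$th layer is the sum of the objects $\Sigma^jc_r\otimes c_s$ with $r+s=j$. By Lemma \ref{moore}, the fixed points of $(X\otimes X)/(X\otimes X)^{(j)}$ are therefore $j$-connected. Since $X$ has dimension $\le d-1$, Lemma \ref{approx} gives maps
\begin{equation}\label{lift}
[X,(X\otimes X)^{(d-1)}]\longrightarrow[X,(X\otimes X)^{(d)}]\longrightarrow[X,\cell{Y\times Y}]
\end{equation}
of which the first is surjective and the second is bijective.

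For $j\in\ZZ$, let $g_j:X\to(X\otimes X)^{(d)}$ be the unique lift of $w$ followed by the map $y\mapsto(\psi^jy,y)$. The functor $\Phi$ is exact and symmetric monoidal, so
$$\Phi\big((X\otimes X)^{(d)}\big)=(A\otimes A)/\Fil^{d+1}.$$
By \ref{fil}, the composite $\tr\circ\Phi(g_j)$ defines a pairing of filtered spectra
$$\beta_j:A\otimes A\to\Sigma\one(d).$$
For any such pairing $b$, write $b^t$ for its composite with the interchange of factors, and write $b^\sharp:A\to\Sigma A^\vee$ for its adjoint.

\begin{lem}\label{forms}
{\rm 1)} On underlying spectra, $\beta_j^\sharp\simeq\theta\circ\psi^j$. On associated graded spectra, $\beta_j^\sharp$ is null.

{\rm 2)} There is a filtered self-equivalence $\alpha$ of $A$ with $\beta_j\circ(\alpha\otimes1)\simeq\beta_{j-1}$ for all $j$.

{\rm 3)} We have $\beta_j^t\simeq\beta_{-j}$.
\end{lem}

\begin{proof}
The first assertion of 1) holds by construction. By \eqref{lift}, $\beta_j$ factors through $\Sigma\one(d-1)$. So $\beta_j^\sharp$ factors through $\Sigma A^\vee(-1)\to\Sigma A^\vee$, which is null on associated graded spectra.

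For 2), use Lemma \ref{approx} to choose a filtered map $a:X\to X$ with $wa\simeq\psi^{-1}w$. It induces a chain map of $C_\bullet$ lifting an automorphism of $M_Y$. As $C_\bullet$ is minimal, this chain map is an automorphism. So $a$ is an equivalence on each layer, and $\alpha=\Phi(a)$ is a filtered equivalence. The uniqueness of lifts in \eqref{lift} gives $(a\otimes1)g_j\simeq g_{j-1}$, which proves 2).

For 3), let $\sigma$ interchange the factors of $X\otimes X$. The uniqueness of lifts gives $\sigma g_j\simeq g_{-j}a^{-j}$. Now apply $\Phi$ and use $\tr\circ\psi\simeq\tr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selfdual}]
Let $b$ be either $\beta_1-\beta_0$ or $\beta_0$. Define a filtered spectrum $Z(b)$ by the cofiber sequence
\begin{equation}\label{Zb}
A^\vee\to Z(b)\to A\xrightarrow{\ b^\sharp\ }\Sigma A^\vee .
\end{equation}
By Lemmas \ref{perfect} and \ref{forms}.1, the underlying spectrum of $Z(\beta_1-\beta_0)$ is the fiber of $\psi-1$, which is $\one$. The underlying spectrum of $Z(\beta_0)$ is zero. In both cases $b^\sharp$ is null on associated graded spectra. So by \eqref{dualfil},
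$$\Sigma^k\gr^kZ(b)\simeq A_k\vee\Sigma^dDA_{d-k},$$
and the filtration is concentrated in degrees $0$ through $d$.

We check that $Z(b)$ is a resolution. The spectrum $\Fil^0Z(b)$ is $\one$ or zero, so it has parity $0$. Let $1\le k\le d$. By Proposition \ref{parity}, both $\Fil^kA$ and
$$\Fil^kA^\vee=D\Phi(X^{(d-k)})$$
have parity $k$. Hence so does $\Fil^kZ(b)$.

We check that $Z(b)$ is self-dual. By Lemma \ref{reflexive}, the map $A\to A^{\vee\vee}$ is an equivalence on each layer, and so is a filtered equivalence. Dualizing \eqref{Zb} therefore identifies $Z(b)^\vee$ with the fiber of $(b^t)^\sharp$. For $b=\beta_0$ we have $b^t\simeq b$. For $b=\beta_1-\beta_0$, Lemma \ref{forms} gives
$$b^t\simeq\beta_{-1}-\beta_0\simeq-\,b\circ(\alpha\otimes1).$$
Thus $(b^t)^\sharp\simeq-b^\sharp\alpha$, with $\alpha$ a filtered equivalence. In both cases $Z(b)^\vee\simeq Z(b)$. This proves 1).

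For 2), take the wedge of $Z(\beta_1-\beta_0)$ with $n-1$ copies of $Z(\beta_0)$. This is a self-dual resolution of $\one$ with the stated terms. By Theorem \ref{alg} and the Krull--Schmidt theorem, $C_k$ is a sum of summands of systems $M_{\GG/P}$ with $\dim C_{\GG^1}(P)\ge k$. Lemmas \ref{isotypic} and \ref{susp} then show that $B_k$ is a finite wedge of even suspensions of spectra $E^{hPL}$, for these same groups $P$. If $k\ge d/2$, then $P$ is central by \eqref{cent}.
\end{proof}

\begin{rem}\label{shape}
Suppose that $F\subseteq\SS$ has central Sylow $p$-subgroup. Then $\Sigma^dDE^{hF}\simeq E^{hF}$. For odd $p$, the order of $F$ is prime to $p$, and this follows from \ref{inputs}(a). For $p=2$ one also uses that the center acts trivially on the dualizing sphere of $\GG$ \cite{BGHS}.

So in Theorem \ref{B} the terms in degrees $k\le d/2$ are finite wedges of suspensions of spectra $E^{hF}$, and the remaining terms are obtained from these by applying $\Sigma^dD$. This is the pattern found in \cite{GHMR}, where $\Sigma^4DE^{hG_{24}}$ appears as $\Sigma^{48}E^{hG_{24}}$. We do not assert that $DE^{hF}$ is a suspension of $E^{hF}$ for every $F$ at every height. This is why the duals remain in the statement of Theorem \ref{B}.
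\end{rem}

\end{document}
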